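# Strong approximation with the optimal exponent for the empirical process of stationary sequences

Claude

*Autonomous unpublished manuscript*

**Abstract.** We approximate the empirical process of a stationary sequence in $\mathbb R^d$ by a Kiefer process. Suppose that the two-point dependence coefficients built on indicators of orthants, or the strong mixing coefficients, are $O(n^{1-p})$ for some $p>2$. Then the almost sure error is $n^{1/p}$ up to a power of $\log n$, and the exponent $1/p$ is best possible for every $p>2$. Under exponential decay, in particular for independent vectors in any dimension, the error is a power of $\log n$. For intermittent maps with parameter $\gamma<1/2$, the optimal exponent is $\gamma$.

*AMS subject classifications:* 60F17, 60G10, 37E05.

*Key words:* strong approximation, Kiefer process, weak dependence, strong mixing, intermittent maps.

## 1. Introduction

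Consider a strictly stationary sequence $(X_i)_{i\in\mathbb Z}$ in $\mathbb R^d$ with marginal distribution function $F$. With the coordinatewise order on $\mathbb R^d$, its empirical process is
$$R_X(s,t)=\sum_{1\le k\le t}\big(\mathbf 1_{X_k\le s}-F(s)\big),\qquad s\in\mathbb R^d,\ t\ge0 .$$
By a Kiefer process we mean a centered Gaussian process $K_X$ with covariance $\min(t,t')\Lambda_X(s,s')$, where
$$\Lambda_X(s,s')=\sum_{k\in\mathbb Z}\operatorname{Cov}(\mathbf 1_{X_0\le s},\mathbf 1_{X_k\le s'}).\tag{1.1}$$
The problem is to construct $K_X$ so that, with $a_n$ as small as possible,
$$\sup_{s\in\mathbb R^d,\,t\in[0,1]}|R_X(s,[nt])-K_X(s,[nt])|=O(a_n)\quad\text{almost surely}.\tag{1.2}$$
For independent real variables, Komlós, Major and Tusnády (1975) reached $a_n=\log^2n$.

The first results under dependence gained only a power of $\log n$ over $\sqrt n$. This is the case in Berkes and Philipp (1977), in Yoshihara (1979), who assumed strong mixing with $\alpha(n)=O(n^{-a})$ for some $a>3$, and in Berkes, Hörmann and Schauer (2009). Weak convergence needs only $a>1$ [Rio (2000)], and Dedecker, Merlevède and Rio (2013) suggested that the same decay should suffice for a strong approximation. They proved this for $d=1$ and for the coefficients $\beta_{2,X}$ recalled in Section 2, which apply to many nonmixing sequences. Their main theorem states that if $\beta_{2,X}(n)=O(n^{1-p})$ with $p>2$, then (1.2) holds with
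$$a_n=n^{1/2-(p-2)^2/(22p^2)}.\tag{1.3}$$
This exponent exceeds $5/11$ for every $p$.

Under the stronger assumption that the coefficients of absolute regularity are $O(n^{1-p})$, with $p\in\,]2,3]$, Dedecker, Merlevède and Rio (2014) obtained $n^{1/p}$ up to logarithms in any dimension, and showed that this power is optimal. To our knowledge, their $n^{1/3}$ has remained the best rate in general dimension even for independent vectors; see the survey in Cattaneo, Masini and Underwood (2026).

More is known for the partial sums of a single real observable. Dedecker, Merlevède and Rio (2023) reached $n^{1/p}$ up to logarithms for $p\le4$, for bounded variables under conditions on four-point coefficients. Rates beyond $n^{1/4}$ have relied on additional structure, as in Berkes, Liu and Wu (2014) for functions of independent variables, or in Cuny, Dedecker, Korepanov and Merlevède (2020) for Hölder observables of intermittent maps.

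In this paper we show that, under the hypothesis that leads to (1.3), one can take
$$a_n=n^{1/p}(\log n)^{d+11/2}\tag{1.4}$$
for every $p>2$ and every $d$. The same holds under the strong mixing condition $\alpha(n)=O(n^{1-p})$. If the coefficients decay exponentially, $a_n$ is a power of $\log n$. Theorem 3.1 gives the rate $n^{\gamma+\varepsilon}$ for intermittent maps with parameter $\gamma\in\,]0,1/2[$. It also contains a lower bound, which shows that neither $\gamma$ nor $1/p$ can be replaced by a smaller exponent. The powers of $\log n$ are not optimized, and we claim no improvement of them in cases where the right power of $n$ was already known.

The method is as follows. We replace the discretized empirical process by a high-dimensional martingale, following Gordin (1969), and interpolate it by a continuous martingale $M$. Such embeddings were used for high-dimensional central limit theorems by Eldan, Mikulincer and Zhai (2020). The integrals $\int\langle g,dM\rangle$ of deterministic functions $g$ would be jointly Gaussian if the bracket of $M$ were deterministic. The main step is to add to each $g$ a small predictable function $w$, linear in $g$, which cancels the fluctuation of the bracket. This is done by a telescoping sum over scales, similar to the paraproducts of Bony (1981). The remaining defect is polylogarithmic, and the classical device of adding a conditionally Gaussian vector removes it.

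The fluctuation of the bracket is controlled by an inequality of the type proved by Rudelson (1999) for independent vectors. The dyadic decomposition of orthants, the conditional construction on dyadic time blocks and the time reversal for maps are taken from Dedecker, Merlevède and Rio (2013, 2014).

Sections 2 and 3 contain the statements for stationary sequences and for intermittent maps. The proofs are in Section 4, except for two estimates on the approximating martingale, which form the Appendix.

## 2. Strong approximation for the empirical process of weakly dependent sequences

Let $\mathcal F_k=\sigma(X_i,\,i\le k)$. We suppose that the probability space carries independent uniform variables $(\delta_l)_{l\in\mathbb Z}$, independent of $(X_i)$. Conditional expectations are computed from regular conditional distributions.

**Definition 2.1.** Let $f_s(x)=\mathbf 1_{x\le s}-F(s)$. For $k\ge1$ set
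$$\beta_{1,X}(k)=\mathbb E\sup_s|\mathbb E(f_s(X_k)\mid\mathcal F_0)|,$$
$$\beta_{2,X}(k)=\max\Big\{\beta_{1,X}(k),\ \sup_{j>i\ge k}\mathbb E\sup_{s,s'}\big|\mathbb E(f_s(X_i)f_{s'}(X_j)\mid\mathcal F_0)-\mathbb E(f_s(X_i)f_{s'}(X_j))\big|\Big\},$$
$$\alpha_2(k)=\sup_{j\ge i\ge k}\ \sup_{E\in\mathcal F_0,\ E'\in\sigma(X_i,X_j)}|\mathbb P(E\cap E')-\mathbb P(E)\mathbb P(E')|,$$
and let $\theta(k)=\min\{\beta_{2,X}(k),\alpha_2(k)\}$.

For $d=1$, $\beta_{2,X}$ is the coefficient of Dedecker, Merlevède and Rio (2013); see Dedecker and Prieur (2007) for examples. The coefficient $\alpha_2(k)$ is at most the strong mixing coefficient $\alpha(k)$.

**Theorem 2.1.** *Assume that $\theta(n)=O(n^{1-p})$ for some $p>2$.*

1. *The series (1.1) converges absolutely.*
2. *There is a Kiefer process $K_X$ such that (1.2) holds with $a_n=n^{1/p}(\log n)^{d+11/2}$.*
3. *If $\theta(n)=O(\exp(-cn^\lambda))$ for some $c,\lambda>0$, one can take $a_n=(\log n)^{d+13/2+1/\lambda}$. If $\theta(n)=0$ for large $n$, one can take $a_n=(\log n)^{d+13/2}$.*

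*On bounded time intervals, the paths of $K_X$ are uniformly continuous for the pseudometric $\sum_{i\le d}|F_i(s_i)-F_i(s_i')|+|t-t'|$, where the $F_i$ are the marginals of $F$.*

The function $F$ may be discontinuous, and $\Lambda_X$ may be degenerate.

For $d=1$, a left-continuous function of bounded variation can be written $f(x)=c+\int\mathbf 1_{x\le s}\,\mu(ds)$ with $\mu$ a finite signed measure. Integrating $R_X-K_X$ against $\mu$ gives the following.

**Corollary 2.1.** *Let $d=1$ and $\theta(n)=O(n^{1-p})$ with $p>2$. For $f$ as above, there is a Brownian motion $W$, possibly degenerate, such that*
$$\sum_{k\le n}\big(f(X_k)-\mathbb Ef(X_0)\big)-W_n=O\big(n^{1/p}(\log n)^{13/2}\big)\quad\text{almost surely}.$$

In particular, this rate holds for the partial sums of any bounded stationary sequence with $\alpha(n)=O(n^{1-p})$, including the range $p>4$.

## 3. Strong approximation for the empirical process of intermittent maps

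The following class is due to Dedecker, Gouëzel and Merlevède (2010).

**Definition 3.1.** A generalized Pomeau–Manneville (GPM) map with parameter $\gamma\in\,]0,1[$ is a topologically transitive map $T$ of $[0,1]$ for which there is a subdivision $0=y_0<\dots<y_r=1$ with the following properties.

1. On each $]y_k,y_{k+1}[$, $T$ agrees with a $C^1$ function $T_k$ on $[y_k,y_{k+1}]$.
2. For $k\ge1$, $T_k$ is $C^2$ and $\inf|T_k'|>1$.
3. $T_0(0)=0$ and $T_0'(0)=1$. On $]0,y_1]$, $T_0$ is $C^2$ with $T_0'>1$, and $T_0''(x)\sim cx^{\gamma-1}$ at $0$ for some $c>0$.

We use three known facts. First, $T$ has a unique absolutely continuous invariant probability $\nu$, whose density lies between two positive multiples of $x^{-\gamma}$ [Zweimüller (1998)]. Second, let $(X_i)$ be the stationary Markov chain whose kernel is the Perron–Frobenius operator of $T$ with respect to $\nu$. Then under $\nu$, for every $n$,
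$$(T,T^2,\dots,T^n)\ \text{ has the law of }\ (X_n,\dots,X_1)\tag{3.1}$$
[Hennion and Hervé (2001), Lemma XI.3]. Third,
$$\beta_{2,X}(n)=O(n^{1-p})\quad\text{for every }p<1/\gamma\tag{3.2}$$
[Dedecker and Prieur (2009), Theorem 3.1; for GPM maps, see (3.2) in Dedecker, Merlevède and Rio (2013)].

Set $R_T(s,t)=\sum_{1\le i\le t}(\mathbf 1_{T^i\le s}-\nu([0,s]))$. We enlarge $([0,1],\nu)$ so that it carries the variables $\delta_l$.

**Theorem 3.1.** *Let $T$ be a GPM map with parameter $\gamma\in\,]0,1/2[$.*

1. *For every $\varepsilon>0$ there is a continuous centered Gaussian process $K_T$ with covariance $\min(t,t')\Lambda_X(s,s')$ such that*
$$\sup_{s,t\in[0,1]}|R_T(s,[nt])-K_T(s,[nt])|=O(n^{\gamma+\varepsilon})\quad\text{almost surely}.$$
2. *For every $\gamma'<\gamma$ and every process $K_T$ with this law, the above supremum divided by $n^{\gamma'}$ tends to infinity in probability. The same is true with $R_X$ in place of $R_T$.*

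By comparison, the exponent obtained by Dedecker, Merlevède and Rio (2013) is $1/2-(1-2\gamma)^2/22+\varepsilon$.

**Remark 3.1.** Given $p>2$ and $0<\gamma'<1/p$, choose $\gamma\in\,]\gamma',1/p[$. By (3.2), the associated chain satisfies the hypothesis of Theorem 2.1. By item 2, (1.2) fails for $a_n=n^{\gamma'}$. Hence the exponent in (1.4) is optimal for every $p>2$. A lower bound for absolutely regular chains was given earlier by Dedecker, Merlevède and Rio (2014).

## 4. Proofs

We write $a\ll b$ for $a\le Cb$, where $C$ does not depend on $n$, and $a\asymp b$ if also $b\ll a$. The symbol $|\cdot|$ denotes the Euclidean norm of a vector and the Hilbert–Schmidt norm of a matrix, and $x\otimes y=xy^\top$. Intervals of time indices are intervals of integers, and $|I|$ is the length of $I$.

### 4.1. Proof of Theorem 2.1

For item 3 we take $p=3$. Let $P$ be the law of $X_0$. Let $\mathcal O$ be the class of products of $d$ lower half-lines, each open or closed, with $\emptyset$ and $\mathbb R$ allowed, and put $f_A=\mathbf 1_A-P(A)$. Each $\mathbf 1_A$ with $A\in\mathcal O$ is a pointwise limit of indicators of closed orthants, so the suprema in Definition 2.1 may be taken over $\mathcal O$. We prove the theorem with all processes indexed by $\mathcal O$.

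Recall Ibragimov's inequality: $|\operatorname{Cov}(V,V')|\le4\alpha\|V\|_\infty\|V'\|_\infty$, where $\alpha$ is the strong mixing coefficient between $\sigma(V)$ and $\sigma(V')$. Together with the definition of $\beta_{1,X}$, it gives $|\operatorname{Cov}(\phi(X_0),\mathbf 1_A(X_k))|\le4\theta(k)$ whenever $|\phi|\le1$. This proves item 1. It also shows that a Kiefer process $K$ satisfies
$$\operatorname{Var}\big(K(A,1)-K(A',1)\big)\ll\sum_{k\ge1}\min\{P(A\triangle A'),k^{1-p}\}\ll P(A\triangle A')^{2a},\qquad a=\frac{p-2}{2(p-1)}.$$

Let $m$ be a power of $2$. On the $i$th axis, take $\emptyset$, $\mathbb R$, and the open and closed half-lines ending at the quantiles $F_i^{-1}(k/m)$, $0<k<m$. Let $\mathcal O_m$ be the class of their products. It has at most $(2m)^d$ elements, and every $A\in\mathcal O$ satisfies
$$A^-\subset A\subset A^+,\qquad P(A^+\setminus A^-)\le d/m,\quad\text{for some }A^\pm\in\mathcal O_m.\tag{4.1}$$
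The covering numbers of $\mathcal O$ are therefore polynomial. By Dudley's entropy theorem [Ledoux and Talagrand (1991), Theorem 11.17], $K$ has a version which is uniformly continuous for $P(A\triangle A')+|t-t'|$ on bounded time intervals, and
$$\mathbb E\sup_{P(A\triangle A')\le d/m}|K(A,1)-K(A',1)|\ll m^{-a/2}.\tag{4.2}$$
On a bounded time interval, this version is a random element of a separable Banach space.

#### 4.1.1. Construction of the Kiefer process

The construction rests on the following coupling, proved in Section 4.1.3.

**Proposition 4.1.** *Let $p>2$ and $c_0\ge1$, and let $N$ be a power of $2$. Let $(Y_t)_{t\in\mathbb Z}$ be a strictly stationary sequence in a Euclidean space, $\mathcal G_t=\sigma(Y_u,\,u\le t)$ and $\mathbb E_t=\mathbb E(\cdot\mid\mathcal G_t)$. Let $\xi_t=f(Y_t)$ be centered vectors in $\mathbb R^D$ with $|\xi_t|\le1$. Assume that, for all $k\ge j\ge2$,*
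$$\mathbb E|\mathbb E_0\xi_j|^2+\mathbb E\big|\mathbb E_0(\xi_j\otimes\xi_k)-\mathbb E(\xi_j\otimes\xi_k)\big|^2\le c_0N^{-1}j^{1-p}.\tag{4.3}$$
*If $p<3$, assume also that $\mathbb E|\mathbb E_0\xi_1|^2\le c_0/N$. Let $\mathcal U$ be a finite nonempty subset of the unit ball of $\mathbb R^D$, and let $L=\log_2(2ND\operatorname{card}\mathcal U)$.*

*Then $(Y_t)$ can be coupled with independent centered Gaussian vectors $\chi_1,\dots,\chi_N$ of covariance $\sum_{k\in\mathbb Z}\mathbb E(\xi_0\otimes\xi_k)$, so that $(\chi_t)_{t\le N}$ is independent of $\mathcal G_0$ and*
$$\mathbb P\Big(\max_{k\le N,\,x\in\mathcal U}\Big|\sum_{t=1}^k\langle x,\xi_t-\chi_t\rangle\Big|>CL^{11/2}\Big)\le CL^{-2}.$$
*The constant $C$ depends only on $p$ and $c_0$.*

Let $n$ be a large power of $2$, and let $m$ be the least power of $2$ with $m\ge n^{2/a}$. On each axis, the chosen half-lines cut $\mathbb R$ into $2m$ consecutive intervals, some of them empty. Grouping these dyadically gives $2+\log_2m$ partitions of $\mathbb R$. Taking products, we get $H=(2+\log_2m)^d$ partitions of $\mathbb R^d$ into boxes. Counted with repetitions, there are $D$ boxes in all, with $m\le D\le(4m)^d$.

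Let $Z_i\in\mathbb R^D$ have coordinates $\mathbf 1_B(X_i)-P(B)$, where $B$ runs over these boxes. By binary expansion, each $A\in\mathcal O_m$ is a disjoint union of at most $H$ boxes. Hence there are vectors $x_A$ such that
$$f_A(X_i)=\langle x_A,Z_i\rangle,\qquad|x_A|^2\le H,\qquad|Z_i|^2\le2H.$$

**Lemma 4.1.** *For $j\ge i\ge1$,*
$$\mathbb E|\mathbb E(Z_i\mid\mathcal F_0)|^2\ll H\theta(i),\qquad\mathbb E\big|\mathbb E(Z_i\otimes Z_j\mid\mathcal F_0)-\mathbb E(Z_i\otimes Z_j)\big|^2\ll H^2\theta(i).$$

*Proof.* Let $V$ be the part of $Z_i$ attached to one partition, or the part of $Z_i\otimes Z_j-\mathbb E(Z_i\otimes Z_j)$ attached to one pair of partitions. Put $V_0=\mathbb E(V\mid\mathcal F_0)$. Both have $\ell^1$ norm at most $8$. It suffices to show that $\mathbb E|V_0|^2\ll\theta(i)$.

First, $|V_0|^2\le8|V_0|_\infty$. The indicator of a box is a signed sum of $2^d$ indicators of sets of $\mathcal O$, so $\mathbb E|V_0|_\infty\ll\beta_{2,X}(i)$. When $j=i$, we use here that $f_Af_{A'}$ differs by a constant from $f_{A\cap A'}-P(A)f_{A'}-P(A')f_A$.

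Second, $\mathbb E|V_0|^2$ is the average of $\operatorname{Cov}(\langle e,V_0\rangle,\langle e,V\rangle)$ over all vectors $e$ of signs. By Ibragimov's inequality, it is at most $256\,\alpha_2(i)$. ∎

The second bound is a simple case of the Hilbert space covariance inequality of Dehling (1983).

Let $q\le n$ be a power of $2$, and set
$$N=n/q,\qquad Y_t=(X_{(t-1)q+1},\dots,X_{tq}),\qquad\xi_t=\frac1{q\sqrt{2H}}\sum_{(t-1)q<i\le tq}Z_i .$$
By Lemma 4.1 and Minkowski's inequality, the left side of (4.3) is $\ll\sup_{i>(j-1)q}\theta(i)$. We choose $q$ as follows.

- For item 2, $q$ is the least power of $2$ with $q\ge n^{1/p}$. Then $q^{1-p}\le1/N$. If $p<3$, we also have $\|\mathbb E_0\xi_1\|_2\ll q^{-1}\sum_{i\le q}i^{(1-p)/2}\ll q^{(1-p)/2}$.
- If $\theta(i)\ll\exp(-ci^\lambda)$, $q$ is the least power of $2$ with $cq^\lambda\ge2\log n$. Then $\sup_{i>(j-1)q}\theta(i)\ll n^{-1}\exp(-c(j-1)^\lambda/2)$.
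- If $\theta$ vanishes eventually, $q$ is a fixed power of $2$ beyond which it vanishes.

In each case Proposition 4.1 applies, with $c_0$ independent of $n$, with $\mathcal U=\{x_A/\sqrt H:A\in\mathcal O_m\}$, and with $L\asymp\log n$. The family
$$q\sqrt{2H}\,\langle x_A,\chi_1+\dots+\chi_t\rangle,\qquad A\in\mathcal O_m,\ 1\le t\le N,$$
has the law of $(K(A,tq))$. We extend it to a Kiefer process $K$ on $\mathcal O\times[0,n]$ by sampling from the conditional law given these values. This yields a coupling of $(X_i)_{i\le n}$ with $K$ in which $K$ is independent of $\mathcal F_0$.

Now let $n=2^l$. By the transfer theorem [Kallenberg (2002), Theorem 6.10], there is a measurable function $K^{(l)}$ of $(X_i)_{i\le2n}$ and $\delta_l$ such that $((X_{n+i})_{i\le n},K^{(l)})$ has the law of this coupling. Then $K^{(l)}$ is independent of $\mathcal F_n\vee\sigma(\delta_j,\,j<l)$. For the finitely many small $l\ge0$, and for the time interval $[0,1]$, we use Kiefer processes built from $\delta_l$ alone and from $\delta_{-1}$ alone.

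All these processes are mutually independent. Therefore the relations
$$K_X(\cdot,2^l+t)=K_X(\cdot,2^l)+K^{(l)}(\cdot,t),\qquad0\le t\le2^l,$$
define a Kiefer process with the stated continuity.

#### 4.1.2. Upper bound for the approximation error

Consider the coupling on $[0,n]$. By Proposition 4.1, outside an event of probability $\ll L^{-2}$,
$$\max_{A\in\mathcal O_m,\,t\le N}|R_X(A,tq)-K(A,tq)|\ll qHL^{11/2}.$$
Between consecutive multiples of $q$, $R_X(A,\cdot)$ moves by at most $q$. Each $K(A,\cdot)$ is a Brownian motion with bounded variance parameter. By a union bound, outside an event of probability $e^{-L}$, these motions move by $\ll\sqrt{qL}$ on all such intervals and for all $A\in\mathcal O_m$.

By (4.1) and $m\ge n$, for $A\in\mathcal O$ and $k\le n$,
$$R_X(A^-,k)-d\le R_X(A,k)\le R_X(A^+,k)+d.$$
Summing (4.2) over unit time increments gives
$$\mathbb E\max_{k\le n}\sup_{P(A\triangle A')\le d/m}|K(A,k)-K(A',k)|\ll nm^{-a/2}\le1.$$
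So this maximum exceeds $L^2$ with probability $\ll L^{-2}$. Since $H\ll(\log n)^d$, we conclude that
$$\mathbb P\Big(\max_{k\le n}\sup_{A\in\mathcal O}|R_X(A,k)-K(A,k)|>Cq(\log n)^{d+11/2}\Big)\ll(\log n)^{-2}.\tag{4.4}$$

The right side is summable along $n=2^l$. By the Borel–Cantelli lemma, the error on the block $]2^l,2^{l+1}]$ is almost surely $O(q_l\,l^{d+11/2})$, where $q_l$ is the corresponding value of $q$. In the three cases, $q_l$ is of order $2^{l/p}$, $l^{1/\lambda}$ and $1$. Summing over $l\le\log_2n$ proves items 2 and 3. ∎

#### 4.1.3. Gaussian approximation

We prove Proposition 4.1. Here and in the Appendix, constants depend only on $p$ and $c_0$. Write $N=2^\ell$, so that $\ell+1\le L$.

**Step 1. Martingale approximation.** Let $\mathcal P_t=\mathbb E_t-\mathbb E_{t-1}$. By (4.3), $\xi_v=\sum_{t\le v}\mathcal P_t\xi_v$ in $\mathbb L^2$. By stationarity, $\sum_{i\ge j}\|\mathcal P_0\xi_i\|_2^2=\|\mathbb E_0\xi_j\|_2^2$. Since $p>2$,
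$$\sum_{i\ge2}\|\mathcal P_0\xi_i\|_2\le\sum_{h\ge1}2^{h/2}\|\mathbb E_0\xi_{2^h}\|_2\ll N^{-1/2}.\tag{4.5}$$
For an interval $I$ and $k\ge1$, define
$$S(I)=\sum_{v\in I}\xi_v,\qquad\Delta_t^k=\sum_{i=0}^k\mathcal P_t\xi_{t+i},\qquad M^k(I)=\sum_{t\in I}\Delta_t^k,\qquad\mathcal R^k(I)=\sum_{v\in I}\mathbb E_{v-k-1}\xi_v .$$
We allow $k=\infty$ in $\Delta^k$ and $M^k$, and we write $\Delta=\Delta^1$ and $M=M^1$.

We have $\mathcal R^k(I)=\sum_{i>k}\sum_{v\in I}\mathcal P_{v-i}\xi_v$, and each inner sum is a sum of martingale differences. Hence (4.5) and Doob's inequality give
$$\|\mathcal R^k(I)\|_2+\|M^k(I)-M(I)\|_2\ll\sqrt{|I|/N},\qquad\Big\|\max_{k\le N}|\mathcal R^1(]0,k])|\Big\|_2\ll1.\tag{4.6}$$
For $I=\,]s,e]$, one has $S(I)-\mathcal R^1(I)-M(I)=\mathcal P_s\xi_{s+1}-\mathcal P_e\xi_{e+1}$. Therefore
$$|S(I)-M(I)|\le4+|\mathcal R^1(I)|.\tag{4.7}$$

Note that $|\Delta_t|\le4$, and that the eigenvalues of $\Sigma=\mathbb E(\Delta_0\otimes\Delta_0)$ lie in $[0,4]$. The covariance of $\Delta_0^\infty$ is
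$$\sum_{i,j\ge0}\mathbb E(\mathcal P_0\xi_i\otimes\mathcal P_0\xi_j)=\sum_{k\in\mathbb Z}\mathbb E(\xi_0\otimes\xi_k).$$

**Step 2. Continuous time.** Only the law of $(Y_t)$ matters, so we may realize it as follows. Take $(Y_t)_{t\le0}$ and an independent real Brownian motion $B$. For $t\ge1$, generate $Y_t$, with the correct conditional law, as a measurable function of $(Y_u)_{u<t}$ and $B_t-B_{t-1}$.

Let $\mathcal H_s$ be the completion of $\mathcal G_0\vee\sigma(B_r,\,r\le s)$. For an integer $t\ge0$, a function of $(Y_u)$ has the same conditional expectation given $\mathcal H_t$ as given $\mathcal G_t$. From now on, $\mathbb E_t$ refers to $\mathcal H_t$.

By Itô's representation theorem, $M_s=\mathbb E(M(]0,N])\mid\mathcal H_s)$ is a continuous martingale, and $M_t-M_{t-1}=\Delta_t$. Let $\Theta_t=\langle M\rangle_t-\langle M\rangle_{t-1}$ be the increments of its matrix bracket. They are nonnegative definite, and $\mathbb E_{t-1}\Theta_t=\mathbb E_{t-1}(\Delta_t\otimes\Delta_t)$.

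For $s\in[t-1,t]$ we have $\mathbb E(\operatorname{tr}(\langle M\rangle_t-\langle M\rangle_s)\mid\mathcal H_s)\le16$. The energy inequality for continuous increasing processes [Dellacherie and Meyer (1982), Chapter VI] then gives $\mathbb E(\operatorname{tr}\Theta_t)^k\le k!\,16^k$. Thus
$$\mathbb E\exp(\operatorname{tr}\Theta_t/32)\le2.\tag{4.8}$$

Put $Q_t=\Theta_t-\Sigma$ for $t\in\,]0,N]$ and $Q_t=0$ otherwise. For $g,h\in\ell^2(\mathbb Z;\mathbb R^D)$, write
$$(Qg)_t=Q_tg_t,\qquad Q(g,h)=\langle Qg,h\rangle,\qquad\Theta(g,h)=\sum_{t=1}^Ng_t^\top\Theta_th_t .$$

**Step 3. A scale of norms.** On $\ell^2(\mathbb Z;\mathbb R^D)$, let $(\tau g)_t=g_{t+1}$ and $\partial=1+N^{-1}-\tau$. The Fourier symbol of $\partial$ is $1+N^{-1}-e^{i\varphi}$, $|\varphi|\le\pi$. It has positive real part, and its modulus $\mu$ satisfies
$$\mu\ge\max\{N^{-1},|1-e^{i\varphi}|\},\qquad\mu\asymp N^{-1}+|\varphi|.$$
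Let $|\partial|$ be the operator with symbol $\mu$, and put $\|g\|_*^2=\langle g,|\partial|g\rangle$.

We have $\int d\varphi/\mu\ll L$. Moreover, for $k\le N$, the Fourier transform of $\mathbf 1_{]0,k]}$ has modulus $\ll1/\mu$. Using the Cauchy–Schwarz inequality for the first bound, we obtain
$$\sup_t|g_t|^2\ll L\|g\|_*^2,\qquad\|x\mathbf 1_{]0,k]}\|_*^2\ll L|x|^2\quad(x\in\mathbb R^D,\ k\le N).\tag{4.9}$$

Let $\kappa=C_1L^{7/2}$, where $C_1\ge1$ is a constant, and set
$$\omega_j=9\kappa^22^j,\qquad\Omega_j=\Sigma+\omega_j|\partial|,\qquad\|g\|_{(j)}^2=\langle g,\Omega_jg\rangle=\langle g,\Sigma g\rangle+\omega_j\|g\|_*^2 .$$
The next lemma is proved in the Appendix.

**Lemma 4.2.** *If $C_1$ is large enough, there is an event $\mathcal E\in\mathcal H_N$ with $\mathbb P(\mathcal E^c)\ll L^{-2}$ on which, for all $0\le j\le\ell$ and all $g,h$,*
$$|Q(g,h)|\le\kappa\,\omega_j^{-1/2}\|g\|_{(j)}\|h\|_{(j)}.\tag{4.10}$$

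**Step 4. The predictable correction.** For $0\le j\le\ell$ define
$$G_j=\tau(\Sigma+\omega_j\partial)^{-1},\qquad\Pi_j=G_j\Sigma,$$
and put $\Pi_{\ell+1}=0$. The Neumann series
$$G_j=\sum_{k\ge1}\omega_j^{k-1}\big(\Sigma+\omega_j(1+N^{-1})\big)^{-k}\tau^k$$
shows that $(G_j^*g)_t$ depends only on $(g_u)_{u<t}$.

The Fourier transform and an eigenbasis of $\Sigma$ diagonalize all these operators. For an eigenvalue $\sigma$ of $\Sigma$, the symbol of $\Sigma+\omega_j\partial$ has modulus at least $(\sigma+\omega_j\mu)/\sqrt2$. Also,
$$1-\Pi_j=\big((1-\tau)\Sigma+\omega_j\partial\big)(\Sigma+\omega_j\partial)^{-1},$$
and $\sigma\le4\le\omega_j$. So the symbols of $G_j$ and $1-\Pi_j$ are bounded in modulus by
$$\frac{\sqrt2}{\sigma+\omega_j\mu}\qquad\text{and}\qquad\frac{2\sqrt2\,\omega_j\mu}{\sigma+\omega_j\mu}$$
respectively. The second bound gives
$$\|g-\Pi_jg\|_{(j)}^2\le8\,\omega_j\|g\|_*^2 .\tag{4.11}$$
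This also holds for $j=\ell+1$, because $\sigma\le\omega_{\ell+1}\mu$.

The first bound gives $\|G_j\Omega_0^{1/2}z\|_{(j)}\le\sqrt2\,\|z\|_{\ell^2}$. Hence, on $\mathcal E$, for every $u$,
$$\|G_j^*Qu\|_{(0)}=\sup_{\|z\|_{\ell^2}\le1}Q(u,G_j\Omega_0^{1/2}z)\le\sqrt2\,\kappa\,\omega_j^{-1/2}\|u\|_{(j)}.\tag{4.12}$$

Let $g$ be supported in $]0,N]$. Define the deterministic sequences
$$v=g-\Pi_0g,\qquad u^0=2g-\Pi_0g-\Pi_1g,\qquad u^j=\Pi_{j-1}g-\Pi_{j+1}g\quad(1\le j\le\ell).$$
Norms with consecutive indices differ by a factor at most $\sqrt2$. So (4.11) yields
$$\|u^j\|_{(j)}\ll\omega_j^{1/2}\|g\|_*,\qquad\|v\|_{(0)}\ll\kappa\|g\|_* .$$
Since $Q$ is symmetric, the following sum telescopes:
$$\sum_{j=0}^\ell Q(u^j,\Pi_jg)=2Q(g,\Pi_0g)-Q(\Pi_0g,\Pi_0g)=Q(g,g)-Q(v,v).\tag{4.13}$$

We define the correction $w$ by the equation
$$w=-\frac12\sum_{j=0}^\ell G_j^*Qu^j-G_0^*Qw.\tag{4.14}$$
At time $t$, the right side involves $Q_s$ and $w_s$ only for $1\le s<t$. Thus (4.14) determines $w$ recursively, on the whole probability space. Each $w_t$ with $t\ge1$ is $\mathcal H_{t-1}$-measurable and linear in $g$. Moreover $w\in\ell^2$, since $Qw$ has finite support.

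On $\mathcal E$, (4.12) gives $\|w\|_{(0)}\le C\kappa L\|g\|_*+\frac{\sqrt2}3\|w\|_{(0)}$, and therefore
$$\|w\|_{(0)}\ll\kappa L\|g\|_* .$$

Take the scalar product of (4.14) with $\Sigma g$ and use (4.13). This gives
$$2\langle w,\Sigma g\rangle=-Q(g,g)+Q(v,v)-2Q(w,g-v).$$
Because $g$ is supported in $]0,N]$, we have $\Theta(h,g)=\langle h,\Sigma g\rangle+Q(h,g)$ for every $h$. Expanding $\Theta(g+w,g+w)$, we find that $Q(g,g)$ and $Q(w,g)$ cancel:
$$\Theta(g+w,g+w)=\langle g,\Sigma g\rangle+Q(v,v)+2Q(w,v)+\Theta(w,w).$$
We bound the last three terms by (4.10) with $j=0$, noting that $\Theta(w,w)\le\langle w,\Sigma w\rangle+Q(w,w)$. It follows that there is a deterministic $b\asymp\kappa L\asymp L^{9/2}$ such that, on $\mathcal E$ and for all $g$ supported in $]0,N]$,
$$\big|\Theta(g+w,g+w)-\langle g,\Sigma g\rangle\big|\le b^2\|g\|_*^2,\qquad\Theta(w,w)\le b^2\|g\|_*^2 .\tag{4.15}$$

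**Step 5. The Gaussian vectors.** For $g$ supported in $]0,N]$, set
$$U_s(g)=\sum_{t=1}^N\langle g_t+w_t,\ M_{t\wedge s}-M_{(t-1)\wedge s}\rangle,\qquad\Phi(g)=\langle g,\Sigma g\rangle+2b^2\|g\|_*^2 .$$
Then $U(g)$ is a continuous local martingale, linear in $g$, with $\langle U(g)\rangle_N=\Theta(g+w,g+w)$.

Let $\zeta$ be the first time $s$ at which the quadratic form $g\mapsto\Phi(g)-\langle U(g)\rangle_s$ on $\mathbb R^{ND}$ is not positive definite, with $\zeta=N$ if there is no such time. By continuity, this form is nonnegative at time $\zeta$. Let $U'$ be a random linear form which, given $B$ and $(Y_t)$, is centered Gaussian with variance $\Phi(g)-\langle U(g)\rangle_\zeta$.

The local martingale $\exp(iU_s(g)+\frac12\langle U(g)\rangle_s)$ is bounded up to time $\zeta$. Hence
$$\mathbb E\big(e^{i(U_\zeta(g)+U'(g))}\mid\mathcal G_0\big)=e^{-\Phi(g)/2}.$$
Thus $U_\zeta+U'$ is exactly Gaussian, has variance $\Phi$, and is independent of $\mathcal G_0$. Sampling from the appropriate conditional law given $U_\zeta+U'$, we can write
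$$U_\zeta(g)+U'(g)=\sum_{t=1}^N\langle g_t,W_t\rangle+W'(g).$$
Here the $W_t$ are independent $\mathcal N(0,\Sigma)$ vectors, $W'(g)$ is $\mathcal N(0,2b^2\|g\|_*^2)$, and $(W_t)$ is independent of $\mathcal G_0$.

Brackets are increasing, so (4.15) shows that $\zeta=N$ on $\mathcal E$. On this event,
$$\sum_{t=1}^N\langle g_t,\Delta_t-W_t\rangle=W'(g)-U'(g)-\sum_{t=1}^N\langle w_t,\Delta_t\rangle .$$
By (4.15) again, on $\mathcal E$ the conditional variance of $U'(g)$ is at most $3b^2\|g\|_*^2$. The last sum is the terminal value of a continuous local martingale whose bracket is at most $b^2\|g\|_*^2$ on $\mathcal E$. Gaussian tails and the exponential inequality for continuous local martingales give
$$\mathbb P\Big(\mathcal E\cap\Big\{\Big|\sum_t\langle g_t,\Delta_t-W_t\rangle\Big|>3z\Big\}\Big)\le6\exp\Big(-\frac{z^2}{6b^2\|g\|_*^2}\Big).$$
Apply this with $z=CbL$ to the at most $2^L$ sequences $g=x\mathbf 1_{]0,k]}$, where $x\in\mathcal U$ and $k\le N$. By (4.9), outside an event of probability $\ll L^{-2}$,
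$$\max_{k\le N,\,x\in\mathcal U}\Big|\sum_{t\le k}\langle x,\Delta_t-W_t\rangle\Big|\ll bL\ll L^{11/2}.$$

Finally, given $(W_t)$, sample $(\chi_t)$ so that the pairs $(W_t,\chi_t)$ are independent centered Gaussian vectors with the covariance of $(\Delta_0,\Delta_0^\infty)$. Independence from $\mathcal G_0$ is preserved. By (4.6), (4.7) and Doob's inequality, the variables
$$\max_{k\le N}\Big|\sum_{t\le k}(W_t-\chi_t)\Big|\qquad\text{and}\qquad\max_{k\le N}\Big|\sum_{t\le k}(\xi_t-\Delta_t)\Big|$$
have second moments $\ll1$. They exceed $L$ with probability $\ll L^{-2}$, which completes the proof. ∎

### 4.2. Proof of Theorem 3.1

*Item 1.* Choose $p\in\,]2,1/\gamma[$ with $1/p<\gamma+\varepsilon$. By (3.2), the coupling of Section 4.1.1 and the bound (4.4) apply to the chain.

Let $n=2^l$. By (3.1) and stationarity, $(T^{2n+1-i})_{i\le n}$ has the law of $(X_i)_{i\le n}$. Transferring the coupling, we obtain a Kiefer process $K^{(l)}$ on $[0,n]$ which is a function of $(T^i)_{i>n}$ and $\delta_l$, and which is independent of $(T^i)_{i>2n}$. It is then independent of $(K^{(j)})_{j>l}$, so these processes are mutually independent. The initial blocks are treated as before.

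The process $K^{(l)}(\cdot,n)-K^{(l)}(\cdot,n-t)$, $0\le t\le n$, is again a Kiefer process. We take it as $K_T(\cdot,n+t)-K_T(\cdot,n)$. Its distance to $R_T(\cdot,n+t)-R_T(\cdot,n)$ at integer times is at most twice the error in (4.4). The Borel–Cantelli lemma and summation over $l$ give the rate. The paths are continuous because $\nu$ has no atoms.

*Item 2.* We may assume that $\gamma'>0$. Fix $s_0\in\,]0,y_1[$. On $]0,s_0]$ we have $T(x)\le x(1+Cx^\gamma)$, hence $T(x)^{-\gamma}\ge x^{-\gamma}-C$. An orbit which enters
$$J=\big]0,(s_0^{-\gamma}+Ck)^{-1/\gamma}\big]$$
therefore stays in $[0,s_0]$ for the next $k$ steps. Take $k=[n^{\gamma'}]$, and note that $\nu(J)\asymp k^{1-1/\gamma}$.

The number of visits to $J$ at times $1,\dots,n$ has mean $n\nu(J)$. By (3.1) and (3.2), for $p\in\,]2,1/\gamma[$, its variance is
$$\ll n\sum_{j\ge1}\min\{\nu(J),j^{1-p}\}\ll n\,\nu(J)^{(p-2)/(p-1)}.$$
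By Chebyshev's inequality, the probability of no visit is $\ll n^{-1}\nu(J)^{-p/(p-1)}$. The exponent of $n$ in this bound tends to $\gamma'/\gamma-1<0$ as $p\to1/\gamma$. So, with probability tending to one, there is $i\in[0,2n-k]$ such that
$$R_T(s_0,i+k)-R_T(s_0,i)=k\,\nu(]s_0,1]).$$
By (3.1), the same holds for $R_X$.

On the other hand, with probability tending to one, all increments of length $k$ of the Brownian motion $K_T(s_0,\cdot)$ between integer times in $[0,2n]$ are $\ll\sqrt{k\log n}=o(k)$. The error up to time $2n$ is then at least a constant times $n^{\gamma'}$. Since $\gamma'<\gamma$ is arbitrary, item 2 follows. ∎

## Appendix

We keep the notation of Section 4.1.3.

### A.1. Conditional covariances of the approximating martingale

Let $I=\,]s,e]\subset\,]0,N]$ have length a power of $2$. Put
$$V_I=\mathbb E_s\big(M(I)\otimes M(I)\big),\qquad\Gamma_I=V_I-|I|\Sigma,\qquad|x|_I^2=x^\top(V_I+|I|\Sigma)x .$$

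**Lemma A.1.** *There is a $\mathcal G_s$-measurable $r_I\ge0$ with $\mathbb Er_I^2\ll|I|/N$ such that, almost surely, for all $x,y\in\mathbb R^D$,*
$$|x^\top\Gamma_Iy|\le(16+r_I)|x|_I|y|+r_I|x||y|_I+(r_I+r_I^2)|x||y|,\tag{A.1}$$
$$|x|_I^2\ll|I|\,x^\top\Sigma x+(1+r_I)^2|x|^2.\tag{A.2}$$

*Proof.* Since $|x|_I^2=x^\top\Gamma_Ix+2|I|x^\top\Sigma x$, (A.2) follows from (A.1) with $y=x$.

To prove (A.1), take $s=0$, and let $\mathbb F$ stand for either $\mathbb E_0$ or $\mathbb E$. We show that $\mathbb F[\langle x,M(I)\rangle\langle y,M(I)\rangle]$ is close to a deterministic quantity which is the same in both cases. In both cases, $\mathbb F\langle x,M(J)\rangle^2\le|x|_I^2$ for every interval $J\subset I$.

We write $\varrho_m$ for nonnegative $\mathcal G_0$-measurable variables, not depending on $x$ or $y$, such that $\mathbb E\varrho_m^2\ll m/N$. They may change from line to line.

For $m=4,8,\dots,|I|/2$, let $J_m=\,]m,2m]$. Let $k=k(m)$ be $1$ if $p<3$, and $[\sqrt m]$ if $p\ge3$. In both cases $k\le m/2$ and $k\le m^{(p-2)/2}$. Put
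$$\widetilde S_m=S(J_m)-\mathcal R^k(J_m)=\sum_{v\in J_m}\sum_{t=v-k}^v\mathcal P_t\xi_v .$$

*(i) The second factor.* By (4.7),
$$\Big|M(I)-\sum_m\widetilde S_m\Big|\le8+|\mathcal R^1(I)|+\sum_m|\mathcal R^{k}(J_m)|.$$
By (4.6) and the Cauchy–Schwarz inequality, replacing $\langle y,M(I)\rangle$ by $\sum_m\langle y,\widetilde S_m\rangle$ costs at most $(8+\varrho_{|I|})|x|_I|y|$.

*(ii) The first factor.* The vector $\widetilde S_m$ is $\mathcal G_{2m}$-measurable. So in $\mathbb F[\langle x,M(I)\rangle\langle y,\widetilde S_m\rangle]$ we may replace $M(I)$ by $M(]0,2m])$ at no cost. Moreover,
$$|\widetilde S_m-M(J_m)|\le4+|\mathcal R^1(J_m)|+|\mathcal R^k(J_m)|.$$
By (4.6), replacing $M(]0,2m])$ by $M^k(]0,2m])$ therefore costs at most $\varrho_m|x|\big(|y|_I+(4+\varrho_m)|y|\big)$.

*(iii) The remaining term.* Write $z=\max(u,v)-k-1$. By orthogonality of the projections,
$$\begin{aligned}\mathbb F\big[M^k(]0,2m])\otimes\widetilde S_m\big]&=\sum_{v\in J_m}\sum_{|u-v|\le k}\ \sum_{t=z+1}^{\min(u,v)}\mathbb F[\mathcal P_t\xi_u\otimes\mathcal P_t\xi_v]\\&=\sum_{v\in J_m}\sum_{|u-v|\le k}\Big(\mathbb F[\xi_u\otimes\xi_v]-\mathbb F[\mathbb E_z\xi_u\otimes\mathbb E_z\xi_v]\Big).\end{aligned}$$
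In these sums $\min(u,v)>m/2$ and $0\le z<2m$. By (4.3), replacing each $\mathbb F[\xi_u\otimes\xi_v]$ by $\mathbb E[\xi_u\otimes\xi_v]$ produces a total error whose $\mathbb L^2$ norm is
$$\ll mk\,N^{-1/2}m^{(1-p)/2}\le\sqrt{m/N}.$$
This error is thus at most $\varrho_m$.

The sum of the terms $\mathbb F[\mathbb E_z\xi_u\otimes\mathbb E_z\xi_v]$ has norm at most
$$2\,\mathbb F\sum_{z=0}^{2m-1}\sum_{i=1}^{k+1}|\mathbb E_z\xi_{z+k+1}|\,|\mathbb E_z\xi_{z+i}| .$$
For $i\ge2$, and also for $i=1$ when $p<3$, the summand has expectation at most $c_0N^{-1}((k+1)i)^{-1/2}$. These terms have total expectation $\ll m/N$, so they contribute at most $\varrho_m^2$.

If $p\ge3$ and $i=1$, we use $|\mathbb E_z\xi_{z+1}|\le1$. These terms have total $\mathbb L^2$ norm $\ll mN^{-1/2}(k+1)^{-1}\le\sqrt{m/N}$, so they contribute at most $\varrho_m$.

Up to the errors listed above, $\mathbb F[\langle x,M(I)\rangle\langle y,M(I)\rangle]$ therefore equals
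$$\sum_m\sum_{v\in J_m}\sum_{|u-v|\le k}x^\top\mathbb E(\xi_u\otimes\xi_v)\,y .$$
Since $m$ runs over powers of $2$, $\|\sum_m\varrho_m\|_2\ll\sqrt{|I|/N}$. Subtracting the case $\mathbb F=\mathbb E$ from the case $\mathbb F=\mathbb E_0$ gives (A.1), with $r_I$ a constant multiple of the sum of all the variables $\varrho$. By continuity, (A.1) holds for all $x,y$ simultaneously. ∎

### A.2. Concentration of the bracket

We use Freedman's inequality for matrices [Tropp (2011), Theorem 1.2]. Let $D_k$ be symmetric $n\times n$ martingale differences with operator norm $\|D_k\|\le R$. Then, for $z,V>0$,
$$\mathbb P\Big(\Big\|\sum_kD_k\Big\|\ge z,\ \Big\|\sum_k\mathbb E_{k-1}D_k^2\Big\|\le V\Big)\le2n\exp\Big(-\frac{z^2/2}{V+Rz/3}\Big).$$
Since $2ND\le2^L$, this has the following consequence. Let $\Xi_k$ be adapted symmetric matrices of size $ND$ with $\|\Xi_k\|\le R$, and let $V>0$. Outside an event of probability $e^{-L}$,
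$$\Big\|\sum_k\mathbb E_{k-1}\Xi_k^2\Big\|\le V\quad\Longrightarrow\quad\Big\|\sum_k(\Xi_k-\mathbb E_{k-1}\Xi_k)\Big\|\ll\sqrt{VL}+RL.\tag{A.3}$$

**Proof of Lemma 4.2.** For $0\le l\le\ell$, let $\mathcal D_l$ be the partition of $]0,N]$ into intervals of length $2^l$. For such an interval $I=\,]s,e]$, write $\mathbb E_I=\mathbb E_s$. Let $\hat I$ be its parent, $I^-$ and $I^+$ its left and right halves, and $g_I$ the mean of $g$ over $I$. Put
$$\rho_\ell=r_{]0,N]},\qquad\rho_l^2=\sum_{I\in\mathcal D_l}(r_I^2+\mathbb E_{\hat I}r_I^2)\quad(l<\ell),\qquad z_t=\operatorname{tr}\Theta_t\,\mathbf 1_{\operatorname{tr}\Theta_t>64L}.$$
Lemma A.1 gives $\mathbb E\rho_l^2\ll1$, and (4.8) gives $\mathbb Ez_t\ll e^{-L}\le1/N$. By Markov's inequality, the event
$$\mathcal E_0=\Big\{\sum_l\rho_l^2\le L^3,\ \ \sum_{t=1}^N(z_t+\mathbb E_{t-1}z_t)\le L^2\Big\}$$
satisfies $\mathbb P(\mathcal E_0^c)\ll L^{-2}$. It suffices to prove that, for each fixed $j\le\ell$, (4.10) holds on $\mathcal E_0$ outside an event of probability $Le^{-L}$. The exceptional event comes from $\ell+1$ applications of (A.3), and we work on $\mathcal E_0$ outside it.

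*Preliminaries.* Let $\eta=(L/\omega_j)^{1/2}$, so that $\eta L^3\le1/C_1$. The implied constants below do not depend on $C_1$. Let $\mathcal B$ be the unit ball of $\|\cdot\|_{(j)}$. For a symmetric bilinear form $\Psi$, put
$$\|\Psi\|=\sup_{g,h\in\mathcal B}|\Psi(g,h)|=\sup_{g\in\mathcal B}|\Psi(g,g)|.$$
We shall show that $\|Q\|\ll\eta L^3=L^{7/2}\omega_j^{-1/2}$. This is (4.10) once $C_1$ is large.

All our forms depend only on the restrictions of $g$ and $h$ to $]0,N]$. Consider the orthogonal complement, for $\|\cdot\|_{(j)}$, of the sequences vanishing on $]0,N]$. In a fixed orthonormal basis of this space, the forms are symmetric matrices of size $ND$ with operator norm $\|\Psi\|$. The matrix square satisfies $\Psi^2(g,g)=\sup_{h\in\mathcal B}\Psi(g,h)^2$.

For $g\in\mathcal B$ we have
$$|g_I|\ll\eta,\qquad\sum_{I\in\mathcal D_l}|I|\,g_I^\top\Sigma g_I\le1,\qquad\sum_{I\in\mathcal D_l}|g_I-g_{\hat I}|^2\ll\eta^2.\tag{A.4}$$
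The first bound follows from (4.9), and the second from Jensen's inequality. The third sum is at most $2^{-l}\sum_t|g_{t+2^l}-g_t|^2$. This is $\ll\|g\|_*^2\le\eta^2$, because $|e^{i2^l\varphi}-1|^2\le2^{l+1}|\varphi|$.

Let $g,h\in\mathcal B$, and let $I\subset J$ be dyadic intervals. By (A.2) and (A.4), $|g_J|_I$ and $|h_J|_I$ are $\ll1+r_I$. Then (A.1) gives
$$|g_J^\top\Gamma_Ih_J|\ll\eta(1+r_I^2),\qquad\text{and}\qquad|g_J^\top\Gamma_Ih_J|\ll\eta\,(|g_J|_I+r_I)\ \text{ if }r_I\le1.\tag{A.5}$$

Define
$$\Psi_l(g,h)=\sum_{I\in\mathcal D_l}g_I^\top\Gamma_Ih_I,\qquad\widetilde\Psi_l(g,h)=\sum_{I\in\mathcal D_l}g_{\hat I}^\top\Gamma_Ih_{\hat I}\quad(l<\ell).$$
By (A.5), $\|\Psi_\ell\|\ll\eta(1+\rho_\ell^2)$. We claim that, for $l<\ell$,
$$\|\Psi_{l+1}\|\le1\quad\Longrightarrow\quad\|\Psi_l-\Psi_{l+1}\|\ll\eta(L^2+\rho_l^2).\tag{A.6}$$
Assume that $\|\Psi_{l+1}\|\le1$. We prove the claim in two steps.

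*From $\Psi_{l+1}$ to $\widetilde\Psi_l$.* Since $\Gamma_J=\Gamma_{J^-}+\mathbb E_J\Gamma_{J^+}$,
$$\widetilde\Psi_l-\Psi_{l+1}=\sum_{J\in\mathcal D_{l+1}}(\Xi_J-\mathbb E_J\Xi_J),\qquad\Xi_J(g,h)=g_J^\top\Gamma_{J^+}h_J .$$
This is a sum of martingale differences. Let $\bar\Xi_J=\Xi_J\mathbf 1_{r_{J^+}\le1}$. By (A.5), $\|\Xi_J-\bar\Xi_J\|\ll\eta\,r_{J^+}^2$, so the terms $\Xi_J-\bar\Xi_J$ contribute $\ll\eta\rho_l^2$ to the sum.

Again by (A.5), $\|\bar\Xi_J\|\ll\eta$. Note that $\mathbb E_J|g_J|_{J^+}^2\le|g_J|_J^2$. Hence, for $g\in\mathcal B$,
$$\sum_J\mathbb E_J\bar\Xi_J^2(g,g)\ll\eta^2\Big(\sum_J|g_J|_J^2+\rho_l^2\Big)\le\eta^2\big(\|\Psi_{l+1}\|+2+\rho_l^2\big)\ll\eta^2L^3 .$$
So (A.3) gives $\|\widetilde\Psi_l-\Psi_{l+1}\|\ll\eta(L^2+\rho_l^2)$. In particular, $\|\widetilde\Psi_l\|\ll1$.

*From $\widetilde\Psi_l$ to $\Psi_l$.* For $g\in\mathcal B$, put $y_I=g_I-g_{\hat I}$ and $x_I=2g_{\hat I}+y_I$. Then
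$$(\Psi_l-\widetilde\Psi_l)(g,g)=\sum_{I\in\mathcal D_l}x_I^\top\Gamma_Iy_I .$$
By (A.2), (A.4) and $\eta\rho_l\le1$, we have $\sum_I|y_I|_I^2\ll1$. Also $\sum_I|g_{\hat I}|_I^2\le\|\widetilde\Psi_l\|+2\ll1$. Thus
$$\sum_I|x_I|_I^2\ll1,\qquad|x_I|\ll\eta,\qquad\sum_I|y_I|^2\ll\eta^2.$$
Now (A.1) and the Cauchy–Schwarz inequality give
$$\|\Psi_l-\widetilde\Psi_l\|\ll(1+\rho_l)\eta+\rho_l\eta+(\rho_l+\rho_l^2)\eta^2\ll\eta(1+\rho_l^2).$$
This proves (A.6).

On $\mathcal E_0$ we have $\sum_l\eta(L^2+\rho_l^2)\le2\eta L^3\le2/C_1$. If $C_1$ is large, a downward induction based on (A.6) shows that $\|\Psi_l\|\le1$ for every $l$, and that
$$\|\Psi_0\|\ll\eta L^3.\tag{A.7}$$

*From $\Psi_0$ to $Q$.* Since $\mathbb E_{t-1}\Theta_t=V_{\{t\}}$,
$$Q-\Psi_0=\sum_{t=1}^N(\Xi_t-\mathbb E_{t-1}\Xi_t),\qquad\Xi_t(g,h)=g_t^\top\Theta_th_t .$$
The forms $\Xi_t$ are nonnegative, and $\|\Xi_t\|\ll\eta^2\operatorname{tr}\Theta_t$. Let $\bar\Xi_t=\Xi_t\mathbf 1_{\operatorname{tr}\Theta_t\le64L}$. On $\mathcal E_0$, the terms $\Xi_t-\bar\Xi_t$ contribute $\ll\eta^2L^2$ to the sum.

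Moreover $\|\bar\Xi_t\|\ll\eta^2L$, and $\bar\Xi_t^2\le C\eta^2L\,\Xi_t$ as quadratic forms. Therefore
$$\Big\|\sum_t\mathbb E_{t-1}\bar\Xi_t^2\Big\|\ll\eta^2L\,(1+\|\Psi_0\|)\ll\eta^2L .$$
By (A.3), $\|Q-\Psi_0\|\ll\eta L+\eta^2L^2$. Together with (A.7), this gives $\|Q\|\ll\eta L^3$. ∎
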